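\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\supp}{\mathrm{supp}}

\begin{document}

\title[Bohnenblust--Hille inequalities uniformly in the order]{Bohnenblust--Hille inequalities for cyclic groups, uniformly in the order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Om_K$ be the cyclic group of order $K\ge2$, and let $f:\Om_K^n\to\C$ have degree at most $d$. We prove that the $\ell_{2d/(d+1)}$ norm of the Fourier coefficients of $f$ is at most $C_\eps d^{1/4+\eps}\|f\|_\infty$, with $C_\eps$ independent of both $n$ and $K$. At the same critical exponent we prove a weak-type inequality with a subpolynomial constant: the $M$ largest Fourier terms approximate $f$ in $L^2$ to within $C_\eps d^\eps M^{-1/(2d)}\|f\|_\infty$. The proofs follow the entropy of a random frequency along a sequence of random restrictions.
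\end{abstract}

\maketitle

\section{Introduction}

Let $P(z)=\sum_{|\al|\le d}c_\al z^\al$ be an analytic polynomial on the torus $\T^n$. Bohnenblust and Hille \cite{BH} proved that
\[
\Big(\sum_{|\al|\le d}|c_\al|^{\frac{2d}{d+1}}\Big)^{\frac{d+1}{2d}}\le C(d)\|P\|_{L^\infty(\T^n)}
\]
with $C(d)$ independent of $n$. Most applications of this \emph{BH inequality} depend on how $C(d)$ grows. The growth is subexponential by \cite{BPS} and at most polynomial by \cite{PT}. On the Boolean cube $\Om_2^n=\{-1,1\}^n$, a subexponential bound was found in \cite{DMP} and polynomial bounds in \cite{Iv,STV}.

Between these two settings lie the groups $\Om_K^n$, where $\Om_K$ consists of the $K$-th roots of unity. Every $f:\Om_K^n\to\C$ has a Fourier expansion
\[
f(z)=\sum_{\al\in\{0,\dots,K-1\}^n}\wh f(\al)z^\al ,
\]
and $f$ has \emph{degree at most $d$} if $\wh f(\al)=0$ whenever $|\al|:=\sum_i\al_i>d$. Slote, Volberg and Zhang \cite{SVZ} proved the BH inequality for such $f$, with constant $C_K^{d^2}$ when $K$ is prime. The constant was made exponential in \cite{BKSVZ}, subexponential in \cite{PR} and polynomial in \cite{SV}. Barbosa, N\'u\~nez-Alarc\'on, Pellegrino and Raposo \cite{BNPR} then obtained $C_Kd^{\beta_K}$ up to logarithmic factors. Here $\beta_2=5/2$, $\beta_3=2.539\ldots$, and $\beta_K$ grows like $\frac12\log K$.

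We lower the exponent and remove the dependence on $K$.

\begin{theorem}[Cyclic BH inequality]\label{thm:strong}
For every $\eps>0$ there is $C_\eps$ such that for all $K\ge2$, all $n,d\ge1$ and all $f:\Om_K^n\to\C$ of degree at most $d$,
\[
\|\wh f\|_{\frac{2d}{d+1}}\le C_\eps\, d^{\frac14+\eps}\,\|f\|_\infty .
\]
\end{theorem}

Let $t_M(f)$ be the $\ell_2$ norm of the Fourier coefficients that remain when the $M$ largest in modulus are deleted.

\begin{theorem}[Weak-type cyclic BH inequality]\label{thm:weak}
Under the same assumptions, for every integer $M\ge1$,
\[
t_M(f)\le C_\eps\, d^{\eps}M^{-\frac1{2d}}\|f\|_\infty .
\]
\end{theorem}

One would like the constant in Theorem \ref{thm:strong} to be bounded, or at least $d^{o(1)}$. We do not prove this. Theorem \ref{thm:weak} does give $d^{o(1)}$ when $n\le\exp(d^{o(1)})$, and it gives $d^{o(1)}$ for every $n$ in the estimate of Sidon constants.

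Section \ref{sec:obstacle} describes the difficulty and the sources of our tools. Section \ref{sec:proof} contains the proofs, and Section \ref{sec:appl} the applications.

\section{The obstacle: the cost of fixing variables}\label{sec:obstacle}

The polynomial bounds above come from a splitting argument introduced in \cite{PT}; a related halving scheme was used for Fourier entropy in \cite{KKLMS}. Fixing a random half of the variables halves the typical degree, and hypercontractivity charges a constant factor for it. After $\log d$ rounds one has lost a power of $d$.

We shall divide the degree by a large number $L$ at a cost much smaller than any fixed power of $L$. The cost measures how concentrated a Fourier coefficient is, as a function of the variables being fixed. Concentration that is built from many small biases can be extrapolated analytically, so it is limited by the supremum norm. Large biases occur only on variables that are likely to appear in a frequency. We find those variables by sampling a small part of the frequency, and we fix them separately. At the end of the descent, the second Fourier level is controlled by a weak $\ell_1$ estimate for the gradient. The only loss of a power of $d$ occurs in Proposition \ref{prop:bottom}, where this estimate is summed over all sizes of the derivatives.

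Several ingredients are known. The commutator bound in Lemma \ref{lem:grad} underlies the comparison of spectral sensitivity with degree in \cite{ABKRT}. Bounds for $L^1$ influences by Bernstein--Markov inequalities appear in \cite{FHKL}. Lemma \ref{lem:pin} is a form of the pinning lemma \cite{Mo,RT}. Lemma \ref{lem:flat} uses a sequential coupling in the manner of Marton \cite{Ma}, and it applies an $L^2$ degree bound to powers of a polynomial, a device familiar from Bernstein--Markov inequalities for even exponents (compare \cite{Ko}).

\section{Proof of Theorems \ref{thm:strong} and \ref{thm:weak}}\label{sec:proof}

Fix a small $\delta>0$, and put $L=\lceil e^{1/\delta^2}\rceil$ and $\eta=L^{-4}$. The numbers $k_0$ and $A$ are sufficiently large in terms of $\delta$, and then $d$ is sufficiently large. The constants $c,C$ are absolute, while $C_\delta$ may depend on $\delta$.

\subsection{Standard facts}
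We write $H$ for Shannon entropy and $D(\cdot\|\cdot)$ for relative entropy. For a density $\pi$ with respect to uniform measure put $D(\pi)=\E\,\pi\log\pi$. We use freely that $\E_\pi\log\Phi\le D(\pi)+\log\E\Phi$ for $\Phi\ge0$.

An \emph{$s$-thinning} of a set keeps each element independently with probability $s$. If $I'$ is an $s$-thinning independent of a random set $S$, then $H(S\cap I'|I')\ge sH(S)$ by Shearer's inequality. Likewise, thinning multiplies relative entropy with respect to a product law by at most $s$.

There is a version with fixed sizes. Let $|S|=j$ and let $T$ be a uniform $m$-subset of $S$. Listing $S$ in random order gives $H(T)\ge\frac mjH(S)+m\log\frac jm-m$. Suppose that $T=S\cap I'$, where $I'$ is an $s$-thinning conditioned on $|T|=m$, and $s\le1/2$. The mutual information of $T$ and $I'$ is then at most $m\log\frac1s+2sj$. So, if $m/(sj)$ lies between two positive absolute constants,
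\begin{equation}\label{eq:shearer}
\tfrac1mH(T|I')\ge\tfrac1jH(S)-C .
\end{equation}

Functions on a cube are identified with their multi-affine extensions. For Hilbert-valued $G$ we use the Bonami--Beckner inequality, and the logarithmic Sobolev inequality $D(|G|^2)\le2\sum_S|S||\wh G(S)|^2$ for $\|G\|_2=1$; see \cite{OD}. For $p\ge2$ and a mean-zero Hilbert-valued $X$ one has $\|a+X\|_p^2\le|a|^2+Cp\|X\|_p^2$. Tensorizing this by Minkowski's inequality gives two further estimates. For the product measure $\mu_y$ on the cube with mean $y\in[-\frac12,\frac12]^n$,
\begin{equation}\label{eq:biased}
\|G\|_{L^p(\mu_y)}^2\le\sum_T(Cp)^{|T|}|\partial_TG(y)|^2 .
\end{equation}
Since $|\sum_{j\ge1}\rho^ja_jz^j|\le2\rho\|a\|_2$ for $\rho\le1/2$, we also get, uniformly in $K$,
\begin{equation}\label{eq:cyclic}
\|G\|_6\le C^d\|G\|_2\qquad\text{for $G$ of degree at most $d$ on }\Om_K^n .
\end{equation}

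Let $g:\Om_2^n\to[-1,1]$ have degree at most $d$. The Bernstein--Walsh inequality for $[-1,1]^n$ gives
\begin{equation}\label{eq:BW}
|g(x+v)|\le C\qquad(x\in[-1,1]^n,\ v\in\C^n,\ \|v\|_\infty\le2d^{-2}).
\end{equation}
By Cauchy's estimates and Littlewood's inequalities for bilinear forms, it follows that on $[-1,1]^n$
\begin{equation}\label{eq:hess}
\sum_i|\partial_ig|\le Cd^2,\quad \sum_i\Big(\sum_j|\partial_{ij}g|^2\Big)^{1/2}\le Cd^4,\quad\sum_{i,j}|\partial_{ij}g|^{4/3}\le Cd^6 .
\end{equation}
Finally, for a nonnegative decreasing sequence and $B\ge1$, dyadic summation gives
\begin{equation}\label{eq:hardy}
\sum_{j\ge0}\Big(Be^j\sum_{i\ge Be^j/4}\rho_i^2\Big)^{1/2}\le C\sum_i\rho_i .
\end{equation}

\subsection{Spectral samples and the reduction to the cube}
Let $g:\Om_2^n\to[-1,1]$ be chosen at random from a finite family of polynomials of degree at most $d$, each satisfying
\begin{equation}\label{eq:L1}
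\sum_i|\partial_ig|\le d^{3/2}.
\end{equation}
For real $k\in[1,d]$, a \emph{restriction of scale $k$} is a triple $\xi=(g,I,x)$, where $I$ is a $k/d$-thinning of $[n]$ and $x$ is uniform outside $I$. Let $h$ be the resulting function of the variables in $I$, and put
\[
p_k(\xi,S)=\Pr(\xi)\,\wh h(S)^2,\qquad S\subset I .
\]
Parseval's identity gives $\sum_{\xi,S}p_k(\xi,S)(1+t)^{|S|}\le e^{kt}$ for $t\ge0$.

\begin{defn}[Spectral sample]
A \emph{$(k,\tau)$-sample} is a random pair $(\xi,S)$ with law $Q\le e^\tau p_k$, such that $\E(1+t)^{|S|}\le e^{5kt}$ for $0\le t\le4$. Its \emph{cost} is $\kappa=D(Q\|p_k)\in[0,\tau]$. If $S$ is never empty, its \emph{deficit} at height $\ell$ is
\[
\Delta=\sum_j\Pr(|S|=j)\Big(\ell-\frac1jH\big(S\,\big|\,\xi,|S|=j\big)\Big)_+ .
\]
\end{defn}

The moment condition implies $\E|S|\le5k$ and passes to thinnings. It holds automatically if $k\ge\tau$, by Jensen's inequality, or if $|S|\le2k$. When we draw auxiliary random sets, we add them to $\xi$ and multiply $p_k$ by their law. Forgetting them later does not increase $\tau$ or $\kappa$, and does not decrease conditional entropies.

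For a restriction of scale $1$, arrange the numbers $\wh h(S)^2$ with $|S|=2$ in decreasing order. Let $v_j$ be the expected sum of those whose rank lies in $[e^{2j},e^{2j+2})$. The theorems rest on the next two statements.

\begin{prop}[Second level]\label{prop:bottom}
For some $j_0\le C\log d$,
\[
\sup_{j\ge j_0}e^jv_j\le d^{\delta},\qquad\sum_{j\ge j_0}e^jv_j\le d^{\frac12+\delta}.
\]
\end{prop}

\begin{prop}[Descent]\label{prop:descent}
Suppose that a $(d,\tau)$-sample satisfies $d/24\le|S|\le d$ and has deficit $\Delta\le C+C(\tau-\kappa)/d$ at height $\ell$. If $\ell\le A\log d$, then $e^{\ell-\tau}\le d^{C\delta}$. If $\ell>A\log d$, then
\[
e^{\ell-\tau}\le e^{-\eta^3\ell}+d^{C\delta}\sup_{j\ge0}e^{j-|j-\ell|/10}v_j .
\]
\end{prop}

We pass from one sample to the next as follows. Let $(\om,\sigma)$ have a law with
\begin{equation}\label{eq:dom}
Q(\om,\sigma)\le e^\tau P(\om)|\wh F_\om(\sigma)|^2 .
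\end{equation}
Here $P$ is a weight, and $F_\om=\sum_\sigma\wh F_\om(\sigma)e_\sigma$ is an orthonormal expansion of a Hilbert-valued function of a variable $y$. In the basic example, $I'\subset I$, $\om=(\xi,I',S\cap I')$, $\sigma=S\setminus I'$ and $P(\om)=\Pr(\xi,I')$. The function $F_\om$ is then $h_{S\cap I'}$, where $h_W$ denotes the coefficient of $x^W$ in the expansion of $h$ in the variables of $I'$.

A \emph{transfer} keeps $\om$ and draws $y$ from a density $\pi=\pi_\om$. Conditioning on $y$ lowers conditional entropies by at most $\E D(\pi)$, which we call the \emph{loss}. The \emph{plain transfer} uses $\pi=|F_\om|^2/\|F_\om\|_2^2$ and preserves $\tau$. On a $(k,\tau)$-sample with $k\ge\tau$ its loss is at most $10k$, by the logarithmic Sobolev inequality. We need other densities too. For fixed $\om$, write $F=F_\om$ and
\[
G=\sum_\sigma\sqrt{Q(\sigma|\om)}\,\frac{\wh F(\sigma)}{|\wh F(\sigma)|}\,e_\sigma,\qquad b=\langle F,G\rangle .
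\]
Call $\pi$ \emph{allowed} if $\pi\le16|F|^2/b^2$. Its \emph{surplus} is $\gamma=\E_\pi\log\frac{16|F|^2}{b^2\pi}\ge0$.

\begin{lemma}\label{lem:transfer}
A transfer with allowed densities replaces $\tau$ by $\tau+4$, and $\kappa$ by at most $\kappa+4-\E\gamma$. This remains true if the indicator of an event is added to $\om$ for the transfer and then forgotten. The \emph{standard density} $\pi\propto|F||G|\mathbf 1_{\{|F|\ge b|G|/2\}}$ is allowed, and it satisfies
\[
D(\pi\,\|\,|G|^2)\le\gamma,\qquad D(\pi)\le\tfrac32\gamma+3\log\|G\|_6 .
\]
On a $(k,\tau)$-sample its loss is therefore at most $\frac32\E\gamma+30k$.
\end{lemma}

\begin{proof}
By \eqref{eq:dom} and Jensen's inequality,
\begin{equation}\label{eq:b}
b^2\ge e^{-\tau}\frac{Q(\om)}{P(\om)},\qquad\log b^2\ge\sum_\sigma Q(\sigma|\om)\log\frac{|\wh F(\sigma)|^2}{Q(\sigma|\om)} .
\end{equation}
This gives the first claim with $\log16$ in place of $4$. An indicator costs a further $\log2$. The normalizing constant $z$ of the standard density is at least $b/2$, so $\pi\le4|F|^2/b^2$. Moreover $\E_\pi\log(|F|^2/\pi)=\log z^2+D(\pi\||G|^2)$. Hence $D(\pi\||G|^2)\le\gamma$, and
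\[
D(\pi)\le\gamma+\E_\pi\log|G|^2\le\gamma+\tfrac13\big(D(\pi)+\log\E|G|^6\big).
\]
On a cube $\|G\|_6^2\le\E(5^{|\sigma|}|\om)$, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:strong} and \ref{thm:weak}]
Let $\|f\|_\infty=1$ and $q=\frac{2d}{d+1}$. For integers $\ell\ge0$ put $M_\ell=\lceil e^{\ell d}\rceil$, $w_\ell=t_{M_\ell}(f)^2$ and $a_\ell=(e^\ell w_\ell)^{1/2}$. H\"older's inequality gives
\[
\|\wh f\|_q\le1+C\|a\|_q\le1+C\|a\|_1^{1/d}\|a\|_2^{1-1/d}.
\]
For independent uniform $u,u'\in\Om_K^n$, define $f_{u,u'}$ on $\Om_2^n$ by substituting $z_i=u_i$ if $x_i=1$, and $z_i=u_i'$ if $x_i=-1$. It has degree at most $d$, so \eqref{eq:hess} gives $\sum_i\|f-\E_if\|_1\le Cd^2$. By \eqref{eq:cyclic}, $\sum_i\|f-\E_if\|_2\le C^d$. There are at most $(m+1)^d$ monomials of degree at most $d$ in $m$ variables, so \eqref{eq:hardy} yields $\|a\|_1\le C^d$. This settles bounded $d$. For large $d$ it remains to prove
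\begin{equation}\label{eq:goal}
\|a\|_\infty^2\le d^{C\delta},\qquad\|a\|_2^2\le d^{\frac12+C\delta}.
\end{equation}

Fix $\ell$ with $w_\ell>0$. Truncate the numbers $|\wh f(\al)|^2$ at the $M_\ell$-th largest one and normalize. This gives a law on frequencies that is bounded by both $1/M_\ell$ and $|\wh f(\al)|^2/w_\ell$. Condition on the likelier of the events $|\supp\,\al|>d/2$ and $|\supp\,\al|\le d/2$. In the second case multiply $f$ by $\lfloor d/2\rfloor$ new variables. Now $f$ has degree at most $2d$, and $d/3\le|\supp\,\al|\le d$ for our random $\al$. Each support carries at most $4^d$ frequencies. Hence the deficit of $\supp\,\al$ at height $\ell$ is at most $C$.

Let $T$ be a uniform subset of $\supp\,\al$, conditioned for each $\al$ on containing between a quarter and three quarters of it. Its deficit is also at most $C$. As a function of $(u,u')$,
\[
\wh{f_{u,u'}}(T)=\sum_{\al:\ \supp\,\al\supset T}2^{-|\supp\,\al|/2}\wh f(\al)\,e_{\al,T},\qquad e_{\al,T}=\prod_{i\in\supp\,\al}\frac{u_i^{\al_i}\pm(u_i')^{\al_i}}{\sqrt2},
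\]
with minus signs on $T$. The $e_{\al,T}$ are orthonormal and have degree at most $2d$. Apply the standard transfer with $(\om,\sigma)=(T,\al)$. By \eqref{eq:cyclic} the loss is at most $\frac32\E\gamma+Cd$. Next choose the real or the imaginary part of $f_{u,u'}$, in proportion to the square of its coefficient at $T$. Let $g(x)$ be its value at $(1-\frac1{2d})x$. These two operations change $\tau$, $\kappa$ and the entropy by at most $C$.

Put $\phi_0=\arccos(1-\frac1{2d})$. Bernstein's inequality along the curves $\phi\mapsto(x_i\cos(\phi_0\pm\phi))_i$, with all choices of signs, proves \eqref{eq:L1} with $2d$ in place of $d$. We have thus built a sample to which Proposition \ref{prop:descent} applies, with degree $2d$ and $\tau=\log(1/w_\ell)+C$. As $\ell$ varies, only two reference distributions for $g$ occur. Propositions \ref{prop:bottom} and \ref{prop:descent} now give \eqref{eq:goal}. The terms with $j<j_0$ are negligible because $v_j\le1$ and $A$ is large.
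\end{proof}

\subsection{The gradient and the second level}

\begin{lemma}\label{lem:grad}
Let $N_u(x)=\#\{i:|\partial_ig(x)|\ge u\}$. Then $\|N_u\|_2\le3d/u$. If $u\le d^{-20}$, then $\Pr(N_u\ge48d/u)\le4^{-t}$, where $t=\lfloor u^{-1/10}\rfloor$.
\end{lemma}

\begin{proof}
Let $\mathcal Nx^S=|S|x^S$, and regard $g$ as a multiplication operator on $L^2$. The map $\phi\mapsto e^{\mathrm i\phi\mathcal N}ge^{-\mathrm i\phi\mathcal N}$ is a trigonometric polynomial of degree at most $d$. Hence $\|[\mathcal N,g]\|\le d$ by Bernstein's inequality. The commutator has entry $\frac12(g(x)-g(y))$ on each edge $xy$ of the cube, and no other entries. Conjugate it by $e^{\mathrm irg}$ and integrate against $\frac1{2\mathrm i}\operatorname{sgn}(r)e^{-u|r|}dr$. The result has norm at most $d/u$, and its entries are
\[
\frac12\cdot\frac{(g(x)-g(y))^2}{(g(x)-g(y))^2+u^2}\ge0 .
\]
So the adjacency operator of the edges with $|\partial_ig|\ge u$ has norm at most $3d/u$. Applying it to the constant $1$ proves the first claim.

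For $0\le l\le t$ put $c_l=1-\frac l{2t}$ and $E_l=\{N_{c_lu}\ge48c_ld/u\}$. Let $x\in E_l$ with $l<t$. By \eqref{eq:hess}, at most $Cd^6(t/u)^{4/3}$ pairs satisfy $|\partial_{ij}g(x)|\ge u/(4t)$. So at least half of the coordinates counted by $N_{c_lu}(x)$ lie in at most $24d/(tu)$ such pairs. Flipping one of these coordinates leads to $E_{l+1}$. The operator bound at level $u/2$ gives
\[
\frac{12d}u\Pr(E_l)\le\frac{6d}u\sqrt{\Pr(E_l)\Pr(E_{l+1})},
\]
and therefore $\Pr(E_{l+1})\ge4\Pr(E_l)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bottom}]
Fix $h$, and put
\[
X=\sum_i\|\partial_ih\|_1,\qquad Y=\sup_{u\le d^{-20}}u\sum_i\Pr(|\partial_ih|\ge u).
\]
Number the variables so that the row norms $r_i$ of the matrix $(\partial_{ij}h(0))$ decrease. By \eqref{eq:hess}, $\sum r_i\le d^5$. Call an entry of row $i$ \emph{small} if its modulus is at most $d^{16}i^{-3/2}$. At most $id^{-22}$ entries of that row are not small. Let $\rho_i$ be the norm of the vector of small entries, and let $a^i$ be this vector normalized. Take $i_0=d^{C_0}$ with $C_0$ a large absolute constant, and let $\rho^*$ be the decreasing rearrangement of $(\rho_i)_{i>i_0}$. We claim that
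\begin{equation}\label{eq:rho}
\sum_i\rho_i^*\le C(1+X),\qquad\sup_{M\ge i_0}M\rho_M^*\le e^{C\sqrt{\log d}}(1+Y).
\end{equation}

For the first bound we may assume $\rho_i\ge i^{-9/8}$. By \eqref{eq:BW}, the polynomial $p(t)=\partial_ih(ta^i)$ is bounded by $C$ for $|t|\le i^{1/4}$. So on the unit disc it is within $Ci^{-5/4}$ of a polynomial of degree $4$. For $t\in[-1,1]$, the Riesz product $\prod_j(1+\mathrm ita^i_jx_j)$ gives $|p(\mathrm it)|\le2\|\partial_ih\|_1$. Hence $\rho_i=p'(0)\le C\|\partial_ih\|_1+Ci^{-5/4}$.

For the second bound we may assume $\rho^*_M\ge1/M$. Choose $\lceil M/2\rceil$ rows with $i\ge M/2$ and $\rho_i\ge\rho_M^*$; the sums over $i$ below run over these rows. They satisfy $\|a^i\|_\infty\le\nu:=3d^{16}M^{-1/2}$. Let $Z$ be an $s$-thinning with $s=M^{-2/5}$, let $x$ be uniform, and put
\[
p_i(t)=\partial_ih(x_{Z^c},ta^i_Z/s),\qquad\phi_i=\sum_j|\partial_{ij}h|^{4/3}.
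\]
Then $\E p_i'(0)=\rho_i$. By H\"older's and Jensen's inequalities and \eqref{eq:hess},
\[
\sum_i\E|p_i'(0)|^{4/3}\le s^{-1/3}(\nu^4+s\nu^2)^{1/3}\sum_i\E\phi_i\le d^{C}M^{-1/3}.
\]
So there is $u_1=d^{C}/M$ with $\sum_i\E\min(|p_i'(0)|,u_1)\ge M\rho_M^*/4$. By \eqref{eq:BW}, each $p_i$ is bounded by $C$ for $|t|\le M^{1/20}$. On $[0,1]$ it is thus within $CM^{-2}$ of a polynomial of degree $40$. Interpolating at $41$ points, we find $t\in[0,1]$ with
\[
\sum_i\E\min(|p_i(t)|,u_1)\ge cM\rho_M^* .
\]
Round $(x_{Z^c},ta^i_Z/s)$ to independent signs $x'$ with these means. The law of $x'$ has density $\varphi_i=\prod_j(1+ta^i_jx_j)$, and $\|\varphi_i\|_p\le e^{p/2}$. The martingale inequality of type $4/3$ gives
\[
\E|\partial_ih(x')-p_i(t)|^{4/3}\le Cs\,\E\varphi_i\phi_i\le sd^C(\E\phi_i)^{0.99}.
\]
These errors sum to at most $d^CM^{-0.39}$. The corresponding $L^1$ errors sum to at most $M^{1/4}(d^CM^{-0.39})^{3/4}$, which is negligible. Also $\E\varphi_i\mathbf 1_{\{\varphi_i>e^y\}}\le Ce^{-cy^2}$ and $Mu_1=d^C$. Therefore
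\[
M\rho_M^*\le e^{C\sqrt{\log d}}\sum_i\E\min(|\partial_ih|,u_1)\le e^{C\sqrt{\log d}}\big(1+Y\log(Mu_1)\big),
\]
which proves \eqref{eq:rho}.

Let $N=e^j\ge4i_0$. Delete the entries that are not small in the first $d^{10}N$ rows. Delete also all pairs inside the set formed by the first $i_0$ rows and the $\lfloor N/4\rfloor$ other rows with largest $\rho_i$. Fewer than $N^2$ coefficients are deleted. So the weight $V_j$ of the coefficients of rank at least $N^2$ satisfies
\[
V_j\le\sum_{i>N/4}(\rho_i^*)^2+\sum_{i>d^{10}N}r_i^2 .
\]
By \eqref{eq:hardy} and \eqref{eq:rho}, for $j$ in this range,
\[
\sup_j\sqrt{e^jV_j}\le e^{C\sqrt{\log d}}(1+Y),\qquad\sum_j\sqrt{e^jV_j}\le C(1+X).
\]
Now average over restrictions of scale $1$. By \eqref{eq:L1}, $X,Y\le d^{3/2}$ and $\E X\le\sqrt d$. Lemma \ref{lem:grad} and Chernoff's bound, summed over dyadic $u$, give $\E(Y-C)_+\le d^{-10}$. Hence $\E(1+Y)^2\le C$ and $\E(1+Y)(1+X)\le C\sqrt d$, and both assertions follow.
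\end{proof}

\subsection{Two entropy estimates}
Put $\zeta=(\log d)^{-1/3}$. The first estimate still contains the logarithmic loss of the halving argument.

\begin{lemma}\label{lem:crude}
For every $(k,\tau)$-sample and every random $S'\subset S$,
\[
H(S'|\xi)\le\tau\,\E|S'|+Ck(\zeta\tau+\zeta^{-2}+\log k).
\]
\end{lemma}

\begin{proof}
First let $k\le2/\zeta$. Put $p=1+\zeta$, $B=\sum_i\|\partial_ih\|_p^p$ and $\lambda_i=\|\partial_ih\|_p^p/B$. Lemma \ref{lem:grad} gives $\|\sum_i|\partial_ig|^p\|_2\le6d/\zeta$. So the mean of $B^{2/p}$ over restrictions of scale $k$ is at most $C\zeta^{-4}$. By hypercontractivity,
\[
\sum_S\wh h(S)^2\zeta^{|S|}\sum_{i\in S}\lambda_i^{1-2/p}\le B^{2/p}.
\]
With $r=\E|S'|\le5k$, Jensen's inequality now gives
\[
\Big(\frac2p-1\Big)\E\sum_{i\in S'}\log\frac1{\lambda_i}\le r\log\frac{Ce^\tau}{r\zeta^4}+\E|S|^2\log\frac1\zeta\le r\tau+Ck\zeta^{-2}.
\]
Since $\sum_{S'}\prod_{i\in S'}\lambda_i\le e$, we have $H(S'|\xi)\le1+\E\sum_{i\in S'}\log(1/\lambda_i)$. This proves the claim.

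For larger $k$, repeat a $\frac12$-thinning followed by the standard transfer, until the scale lies in $(1/\zeta,2/\zeta]$. In total $\tau$ grows by at most $C\log k$. Since costs are nonnegative, the mean surpluses sum to at most $\tau+C\log k$. The ratio $\E|S'|/k$ does not change, and $H(S'|\xi)/k$ drops by at most $C\log k+C\zeta\tau$. Now apply the first case.
\end{proof}

Let $I'\subset I$ have scale $m$, and suppose that $S\cap I'$ satisfies the moment condition at that scale. One standard transfer and Lemma \ref{lem:crude} show that every random $T'\subset S\cap I'$ satisfies
\begin{equation}\label{eq:crude}
H(T'|\xi,I')\le\tau\,\E|T'|+Cm(\zeta\tau+\log d)+C(k+\tau).
\end{equation}

\begin{lemma}[Pinning]\label{lem:pin}
Let $I'$ be an $s$-thinning of $I$. There is an auxiliary random set $I''\subset I'$ with the following property. Put $\lambda_i=\Pr(i\in S\mid\xi,I'',S\cap I'')$. For every $\theta\ge0$ there is a random $T'\subset S\cap I'$ with
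\[
s\,\E\sum_{i\in S\setminus I''}\Big(\log\frac1{\lambda_i}-\theta\Big)_+\le H(T'|\xi,I')-\theta\,\E|T'| .
\]
\end{lemma}

\begin{proof}
Give the variables independent uniform times in $[0,1]$. Let $I'$ consist of those with time at most $s$. Let $I''$ consist of those with time at most $t$, where $t$ is uniform in $[0,s]$. Reveal $S\cap I'$ in order of time. Put an element in $T'$ if its conditional probability, just before it is revealed, is at most $e^{-\theta}$. By the chain rule, $H(T'|\xi,I')$ is at least the expected sum over $T'$ of minus the logarithms of these probabilities. An unrevealed variable is revealed at time $t$ at rate $1/(1-t)\ge1$, and the inequality follows.
\end{proof}

We also write $\lambda$ for the product law on sets with marginals $\lambda_i$.

\subsection{A transfer with small loss}
Let $\theta$ be large, and put $R=\lfloor e^{\theta/25}\rfloor$, $r=R^2$ and $\nu=R^{-3}$. For a density $\pi$ on a cube with ordered coordinates, put
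\[
m_j=\E_\pi(x_j|x_{<j}),\qquad D^*=\E_\pi\sum_jm_j^2\mathbf 1_{\{|m_j|>\nu^2\}}.
\]
Write $D=D(\pi)$, so that $\E_\pi\sum_jm_j^2\le2D$. Let $D_s=D-\E_ZD(\pi_{Z^c})$, where $Z$ is an $s$-thinning and $\pi_{Z^c}$ is the marginal off $Z$.

\begin{lemma}\label{lem:flat}
Let $F$ be Hilbert-valued with $|F|\le1$.

\textup{(a)} If $F$ is real, $\deg F\le d\le R$ and $\|F\|_{4/3}\le\beta\le1$, then
\[
\E_\pi\log\frac{|F|}\beta\le\frac D4+CD^*+C\,\frac{1+\log(1/\beta)}{\log R}.
\]

\textup{(b)} Let $\beta^2=\sum_S(1+C/R)^{|S|}|\wh F(S)|^2$. Let $\Pi$ be the multi-affine extension of $|F|^{2r}$, and put $X=\frac1r\log_+\sum_S2^{|S|}\wh\Pi(S)^2$. Then
\[
\E_\pi\log\frac{|F|}\beta\le\frac D4+CD^*+D_\nu+C\,\frac{X+\log_+(1/\beta)}{\log R}.
\]
\end{lemma}

\begin{proof}
Draw $x$ from $\pi$, and put $\mu_j=m_j\mathbf 1_{\{|m_j|\le\nu^2\}}$. For complex $s$ we define a point $y(s)$ and a subharmonic function $u(s)$. In case (a) let $Z=\varnothing$ and
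\[
y_j(s)=(1-s\nu)x_j-s(1-\nu)\mu_j,\qquad u(s)=\E\log\frac{|F(y(s))|}\beta .
\]
In case (b) let $Z$ be an independent $\nu$-thinning, and
\[
y_j(s)=\begin{cases}x_j,&j\notin Z,\\-s(1-\nu)\mu_j/\nu,&j\in Z,\end{cases}\qquad u(s)=\frac1{2r}\E\log\frac{|\Pi(y(s))|}{\beta^{2r}} .
\]
Then $\E_\pi\log(|F|/\beta)$ equals $u(0)$ in case (a), and it is at most $u(0)+D_\nu$ in case (b).

\emph{The bound near $s=1$.} For $s\in[0,1]$, round $y(s)$ to independent signs $x'$ with these means. Let $e_j$ be the mean of $x_j'$ given the earlier coordinates of $(x,Z,x')$. In both cases
\[
\E\sum_je_j^2\le2(1-s)^2D+D^* .
\]
Put $W=\prod_jW_j$, where $W_j=1+e_jx_j'$ if $|e_j|\le1/2$, and $W_j=2$ otherwise. Conditioning on one coordinate at a time shows that, for every $\Phi\ge0$ and every set $T$,
\begin{equation}\label{eq:change}
\E\big[\Phi(x')\mathbf 1_{\{T\subset Z\}}/W\big]\le(4\nu)^{|T|}\|\Phi\|_1 .
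\end{equation}
Given $x$, the $W_j$ are independent. So for $a\in\{1,3\}$ we have $\E\log\E(W^a|x)\le\sum_j\E(W_j^a-1)\le C\,\E\sum_je_j^2$. For $\Theta\ge0$ and $p\in\{4/3,2\}$, H\"older's inequality then gives
\[
\E\log\E(\Theta|x)\le\frac1p\log\E\frac{\Theta^p}W+C\,\E\sum_je_j^2 .
\]
In case (a) take $\Theta=|F(x')|$ and $p=4/3$. In case (b) take $p=2$ and $\Theta^2=\sum_{T\subset Z}(Cr)^{|T|}|\partial_TF(x')|^2$. Here $\Pi(y)^{1/(2r)}\le\E(\Theta|x,Z)$ by \eqref{eq:biased} and convexity. In both cases \eqref{eq:change} gives $\E(\Theta^p/W)\le\beta^p$. Hence $u\le D/8+CD^*$ on $[1-c,1]$.

\emph{The bound for $|s|=R$.} In case (a), \eqref{eq:BW} gives $u\le C+\log(1/\beta)$. In case (b), Cauchy--Schwarz gives
\[
|\Pi(y)|^2\le e^{\nu\|y_Z\|_2^2}\sum_{T\subset Z}\nu^{-|T|}\,\partial_T\Pi(x_{Z^c},0)^2 .
\]
We have $\E\,\nu\|y_Z\|_2^2\le2R^2D$. The last sum has mean at most $e^{rX}$ when $x$ is uniform. So $u\le D+X+\log_+(1/\beta)$.

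In the disc of radius $R$ slit along $[1-c,1]$, the outer circle has harmonic measure at most $C/\log R$ at the origin. This proves both claims.
\end{proof}

\begin{lemma}\label{lem:large}
Let $G$ be Hilbert-valued, of degree at most $k$, with $\|G\|_2=1$. Let $\eta'\ge1/\theta$. Suppose that $|\wh G(S)|^2\le e^{\eta'\theta k}\lambda(S)$ for a product law $\lambda$. Suppose also that each $S$ in the spectrum of $G$ has at most $\eta'k$ elements with $\lambda_i>e^{-\theta}$. If $D(\pi\||G|^2)\le\gamma$ and $0<s<1$, then $D_s\le2\gamma+4sk$. Moreover, for some order of the coordinates,
\[
D^*\le Csk+\frac Cs(\eta'k+\gamma+1).
\]
\end{lemma}

\begin{proof}
Let $\|G\|_{4,Z}$ be the $L^4$ norm in the variables of an $s$-thinning $Z$. Then
\[
D-\gamma\le\E_\pi\log|G|^2\le\tfrac12D_s+\E\log\|G\|_{4,Z}^2\le\tfrac12D_s+(D-D_s)+2sk,
\]
where the last step uses hypercontractivity. This is the first claim.

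Order the coordinates by independent uniform times in $[0,1]$. Those later than $1-s$ contribute at most $2D_s$ to the mean of $D^*$. Let $\tilde m_j$ be the analogue of $m_j$ for the density $|G|^2$. The chain rule and Pinsker's inequality give $\E_\pi\sum(m_j-\tilde m_j)^2\le2\gamma$. Moreover,
\[
m_j^2\mathbf 1_{\{|m_j|>\nu^2\}}\le4(m_j-\tilde m_j)^2+4\tilde m_j^2\mathbf 1_{\{|\tilde m_j|>\nu^2/2\}} .
\]
Fix the set revealed by time $t$. Write $G=\sum_VG_Vx^V$, where $V$ runs over sets of unrevealed variables. Let $P_t$ be the law proportional to $|G_V|^2$; it depends on the revealed values. If $j$ comes next, then $\tilde m_j^2\le4P_t(j\in V)$. Put $E=\{j:P_t(j\in V)>\nu^4/16\}$. Before time $1-s$, each variable is revealed at rate at most $1/s$. It therefore suffices to show that
\begin{equation}\label{eq:cover}
\E_\pi\sum_{j\in E}P_t(j\in V)\le C(\eta'k+\gamma+1).
\end{equation}
Let $E'=\{j\in E:\lambda_j\le e^{-\theta}\}$, and let $\mathcal B$ be the event $|V\cap E'|\ge50\eta'k$. Since $|E|\le16ke^{\theta/2}$, we have $\lambda(\mathcal B)\le e^{16k-25\eta'\theta k}$. Hypercontractivity gives $\sum_V\|G_V\|_4^4/\lambda(V)\le9^ke^{\eta'\theta k}$. By Cauchy--Schwarz, $P_t(\mathcal B)$ has mean at most $e^{-2k}$ under $|G|^2$. So the event $P_t(\mathcal B)>e^{-k}$ has probability at most $e^{-k}$ under $|G|^2$, and hence at most $(\gamma+1)/k$ under $\pi$. This proves \eqref{eq:cover}.
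\end{proof}

We now combine these two lemmas. Consider a $(k,\tau)$-sample with $k\ge Lk_0$, whose restriction $\xi$ includes a set $I'\subset I$ of scale $m=k/L$. Let $\tau\le3\theta$, and assume one of the following.
\begin{itemize}
\item[(a)] $\theta\ge30\log d$ and $|S\cap I'|\le2m$. In this case put $U=\varnothing$.
\item[(b)] $\delta\log d\le\theta\le C_\delta\log d$ and $m\ge\log^4d$. The restriction includes a set $I_0\subset I'$. A set $U\subset I\setminus I_0$ with $|U|\le de^\theta$ is determined by $\xi$ and $S\cap I_0$. The values $x_U$ are drawn by the plain transfer that keeps $(\xi,S\setminus U)$.
\end{itemize}
Put $T=(S\cap I')\setminus U$, $\om=(\xi,x_{U\setminus I'},T)$ and $\sigma=S\setminus(I'\cup U)$.

\begin{lemma}[Transfer with small loss]\label{lem:step}
Suppose that a product law $\lambda$, determined by $\om$, satisfies
\begin{equation}\label{eq:spread}
\E\,D\big(Q(\sigma|\om)\,\|\,\lambda\big)\le\eta\theta k,\qquad\E\,\#\{i\in\sigma:\lambda_i>e^{-\theta}\}\le\eta k .
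\end{equation}
Then the variables in $I\setminus(I'\cup U)$ can be fixed by a transfer as in Lemma \ref{lem:transfer}, with loss at most
\[
Cm/\delta+CL(1+\E\gamma).
\]
The result extends to an $(m,\tau+4)$-sample whose set agrees with $T$ outside $U$.
\end{lemma}

\begin{proof}
Here \eqref{eq:dom} holds with $F_\om=(h_{T\cup V})_{V\subset U\cap I'}$, and $|F_\om|\le1$. Given $(\om,\sigma)$, draw $V$ in proportion to the squared coordinates of $\wh F_\om(\sigma)$. Call an outcome \emph{good} if
\[
|\sigma|\le20k,\quad|V|\le5m,\quad Q(\sigma|\om)\le e^{\theta k/L^2}\lambda(\sigma),\quad\#\{i\in\sigma:\lambda_i>e^{-\theta}\}\le k/L^2,
\]
and if these conditions have probability at least $1/2$ given $\om$. In case (b), $\Pr(|V|>5m)\le e^{\tau-3m}$. So by Markov's inequality the bad outcomes have probability at most $1/L$. Add the indicator of goodness to $\om$. On bad outcomes use the standard density. By Lemma \ref{lem:transfer} and Jensen's inequality, they contribute at most $\frac32\E\gamma+Cm$ to the loss.

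On good outcomes keep only the coordinates of $F=F_\om$ with $|V|\le5m$. By \eqref{eq:b} and \eqref{eq:crude},
\begin{equation}\label{eq:logb}
\E\log(1/b^2)\le\tau+1+H(T|\xi)\le Cm\theta/\delta .
\end{equation}
Lemma \ref{lem:large} applies with degree $20k$ and $\eta'=L^{-2}$. For the standard density it gives $D^*+D_\nu\le Cm+CL(1+\gamma)$, on taking $s=1/L$ and $s=\nu$. By the definition of surplus,
\begin{equation}\label{eq:tight}
\E_\pi\log(|F|/b)=\tfrac12(D+\gamma)-\log4 .
\end{equation}

\emph{Case} (a). If $\|F\|_{4/3}\le b$, use the standard density. Lemma \ref{lem:flat}(a) with $\beta=b$, together with \eqref{eq:tight}, gives
\[
D\le Cm+CL(1+\gamma)+C\theta^{-1}\log(1/b).
\]
Otherwise take $\pi\propto|F|^{4/3}\mathbf 1_{\{|F|\ge b/2\}}$. Then $\pi\le2(|F|/b)^{4/3}$, so $\pi$ is allowed and $D\le2\gamma$. Now use \eqref{eq:logb}.

\emph{Case} (b). Use the standard density. Since $\beta\ge b$, Lemma \ref{lem:flat}(b) gives the same bound with the extra terms $C\log(\beta/b)+CX/\theta$. By \eqref{eq:b} and Parseval's identity,
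\[
\E\,\mathbf 1_{\rm good}\,\beta^2/b^2\le e^{\tau+Ck/R}.
\]
So the first extra term contributes at most $Cm$.

For the second, note that $F$ has $J\le e^{Cm\theta/\delta}$ coordinates. Expand $|F|^{2r}$ into $J^r$ products $\prod_{a\le r}h_{T\cup V_a}^2$. The vector of all products $\prod_{a\le r}h_{W_a}^2$, with $W_1,\dots,W_r\subset I'$, has norm at most $1$. It is a polynomial of degree at most $2rd$ in all the variables outside $I'$. Under the reference distribution, $I\setminus I'$ is a thinning of those variables with parameter at most $k/d$. Also $Q(\om)\le e^\tau P(\om)$. Cauchy--Schwarz and Parseval's identity therefore give
\[
\E\,\mathbf 1_{\rm good}\sum_S2^{|S|}\wh\Pi(S)^2\le e^{Crm\theta/\delta}\,e^{\tau}\,e^{2rk}.
\]
Thus $\E\,\mathbf 1_{\rm good}X\le Cm\theta/\delta$, as required.

Finally, after drawing $y$, redraw $V$ in proportion to the squared coordinates of $F(y)$. The set $T\cup V$ gives the new sample.
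\end{proof}

\subsection{The descent}
We treat the two ranges of $\ell$ separately. For large $\ell$, condition \eqref{eq:spread} follows from Lemma \ref{lem:crude}. For small $\ell$ it has to be arranged by a choice of $U$.

\begin{proof}[Proof of Proposition \ref{prop:descent} for $\ell>A\log d$]
Write $\tau_0$ for the initial value of $\tau$. We may assume that $\tau_0\le(1+\eta^3)\ell$. We construct samples at the scales $k=d/L^i\ge k_0$ that satisfy
\begin{equation}\label{eq:inv}
k/48\le|S|\le2k,\qquad\tau\le(1+\eta^2)\ell,\qquad\Delta\le\eta^2\ell .
\end{equation}

Given such a sample with $k\ge Lk_0$, apply Lemma \ref{lem:pin} with $s=1/L$. Put $\ell'=(1+\eta^2)\ell$. By \eqref{eq:crude}, since $A$ and $k_0$ are large,
\[
\E\sum_{i\in S\setminus I''}\Big(\log\frac1{\lambda_i}-\ell'\Big)_+\le\eta^2\ell k,\qquad H(S\cap I''|\xi,I'')\le\ell'\,\E|S\cap I''|+\eta^2\ell k .
\]
Also $H(S|\xi)\ge\ell\,\E|S|-2k\Delta$. So the conditional entropy of $S\setminus I''$ given $(\xi,I'',S\cap I'')$ is at least $\ell'\,\E|S\setminus I''|-C\eta^2\ell k$. The mean entropy of $\lambda$ is at most $\E\sum_{i\in S\setminus I''}\log(e/\lambda_i)$. The difference of these two entropies is the mean relative entropy $\mathcal D$ of $S\setminus I''$ with respect to $\lambda$. Hence
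\begin{equation}\label{eq:near}
\mathcal D+\E\sum_{i\in S\setminus I''}\Big(\ell'-\log\frac1{\lambda_i}\Big)_+\le C\eta^2\ell k .
\end{equation}
For each $S$, condition the auxiliary sets on $\big||S\cap I'|-|S|/L\big|\le|S|^{2/3}$. This multiplies the law by at most $2$. By \eqref{eq:near} and the chain rule, \eqref{eq:spread} holds with $\theta=\ell/2$. Apply Lemma \ref{lem:step}(a). In view of \eqref{eq:shearer}, the new sample has
\[
\tau'\le\tau+5,\qquad\kappa'\le\kappa+5-\E\gamma,\qquad\Delta'\le\Delta+\frac C\delta+\frac{CL}m\,\E\gamma .
\]
There are at most $\delta^2\log d$ steps, and the mean surpluses sum to at most $2\ell$. The relative errors in $|S|$ sum to at most $CLk_0^{-1/3}$. So \eqref{eq:inv} persists.

When $k<Lk_0$, take a $1/k$-thinning conditioned on $|S\cap I'|=2$, and apply the standard transfer. This raises $\Delta$ by at most $C_\delta+\frac34\E\gamma$. In every step the increase of $\Delta$ due to the surplus is thus offset in $\Delta+\frac34\kappa$. We obtain a sample of scale $1$ with $|S|=2$ and
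\begin{equation}\label{eq:final}
\tau\le\tau_0+C\delta\log d,\qquad\tfrac12H(S|\xi)-\tfrac34\kappa\ge\ell-\tfrac34\tau_0-C\delta\log d .
\end{equation}

Put $M=\sup_je^{j-|j-\ell|/10}v_j$. We may assume that $M\le e^{\ell-\tau}$. Let $j$ now denote the random index for which the rank of $S$ lies in $[e^{2j},e^{2j+2})$. Its law is at most $e^\tau v_j$, so $\E(j-\ell)_+\le C$. Moreover,
\begin{gather*}
H(S|\xi)\le2\,\E j+2+H(j),\qquad H(j)\le\tfrac1{10}\E|j-\ell|+C,\\
\kappa\ge\E\log\frac1{v_j}-H(j)\ge\E j-\tfrac1{10}\E|j-\ell|-\log M-H(j).
\end{gather*}
Consequently,
\[
\tfrac12H(S|\xi)-\tfrac34\kappa\le\tfrac34\log M+\tfrac14\E j+\tfrac15\E|j-\ell|+C\le\tfrac34\log M+\tfrac14\ell+C .
\]
Comparison with \eqref{eq:final} gives $e^{\ell-\tau_0}\le d^{C\delta}M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:descent} for $\ell\le A\log d$]
We may assume that $\tau\le\ell$. Put $\tau_k=\tau+4\log_L(d/k)$ and
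\[
\Psi_k(\theta)=\sup\frac1k\big(H(S'|\xi)-\theta\,\E|S'|\big),
\]
where the supremum is over all $(k,\tau_k)$-samples and all random $S'\subset S$. This function of $\theta$ is nonnegative, decreasing, convex and $5$-Lipschitz. Let $\overline\Psi_k$ be its mean over the interval
\[
\mathcal J=[\tau+\delta\log d,\ \tau+2\delta\log d].
\]
It suffices to prove that $\overline\Psi_d\le C\delta\log d$. Indeed, the given sample then satisfies
\[
\ell\,\E|S|-Cd\le H(S|\xi)\le(\tau+2\delta\log d)\,\E|S|+C\delta d\log d .
\]

Set $B=\eta^2\delta\log d$, $s=1/(\eta^2B)$, $N=\lfloor\frac12\log_L\log d\rfloor$ and $k'=k/L^N-sk$. For $k\ge\log^6d$ we claim that
\begin{equation}\label{eq:rec}
\overline\Psi_k\le\max\big(\overline\Psi_{sk},\ \overline\Psi_{k'}+CN/\delta\big).
\end{equation}
For $k<\log^6d$, Lemma \ref{lem:crude} gives $\overline\Psi_k=o(\log d)$. Since $N/\delta\le\delta\log(k/k')$, the recursion \eqref{eq:rec} finishes the proof.

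Assume that $\overline\Psi_{sk}\le\overline\Psi_k$. Fix $\theta\in\mathcal J$, and choose a sample and a subset $S'$ that attain $\Psi_k(\theta)$ up to $1$. Apply Lemma \ref{lem:pin}, and call its $s$-thinning $I_0$. Let $\om_0$ consist of $\xi$, the auxiliary sets and $S\cap I_0$. Put
\[
U=\{i\in I\setminus I_0:\lambda_i\ge e^{-\theta}\},\qquad S^\circ=S\setminus(I_0\cup U),\qquad S''=S'\cap S^\circ .
\]
By \eqref{eq:crude}, $H(S\cap I_0|\xi,I_0)\le C_\delta k$. Since $\E|U|\le5ke^\theta$, we also have $H(S'\cap U|\om_0)\le\theta\,\E|S'\cap U|+5k$. Hence
\begin{equation}\label{eq:calH}
\mathcal H:=H(S''|\om_0)-\theta\,\E|S''|\ge k\Psi_k(\theta)-C_\delta k .
\end{equation}

Next we show that, for most $\theta$, the set $S^\circ$ is nearly distributed as $\lambda$. Put $e_i=\log(1/\lambda_i)-\theta$, which is positive on $S^\circ$. Then $\mathcal H\le\E\sum_{S''}e_i+5k$. Lemma \ref{lem:pin}, followed by a plain transfer to scale $sk$, gives
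\[
\E\sum_{i\in S^\circ}(e_i\mp B)_+\le k\big(\Psi_{sk}(\theta\pm B)+10/s\big).
\]
Add these two inequalities and subtract twice \eqref{eq:calH}. We obtain
\[
2\Big(\E\sum_{S''}e_i+5k-\mathcal H\Big)+\E\sum_{S^\circ\setminus S''}(e_i+B)\le k\,\Xi(\theta),
\]
where
\[
\Xi(\theta)=\Psi_{sk}(\theta-B)+\Psi_{sk}(\theta+B)-2\Psi_k(\theta)+20/s+C_\delta .
\]
Both terms on the left are nonnegative. Also $H(S^\circ|\om_0)\ge H(S''|\om_0)-5k$ and $e_i+\theta\le\frac\theta B(e_i+B)$. So the mean conditional relative entropy $\mathcal D$ of $S^\circ$ with respect to $\lambda$ satisfies
\[
\mathcal D\le\E\sum_{S^\circ}(e_i+\theta)+5k-H(S^\circ|\om_0)\le\frac\theta B\,k\,\Xi(\theta)+Ck .
\]
By convexity, the mean of $\Xi$ over $\mathcal J$ is at most
\[
5B^2/|\mathcal J|+20/s+C_\delta\le26\eta^2B .
\]
Therefore $\mathcal D\le\eta\theta k/3$ for all $\theta$ outside a subset of $\mathcal J$ of relative measure $1/L$.

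For such $\theta$ we perform $N$ steps, keeping $I_0$, $U$ and $\lambda$ fixed. At scale $k_i=k/L^i$, first draw $x_U$ by the plain transfer, with loss at most $10k_i$. Then form $I'$ from $I_0$ and an independent thinning of $I\setminus I_0$, with parameter $(k_{i+1}-sk)/(k_i-sk)$. Then forget $x_{U\cap I'}$ and apply Lemma \ref{lem:step}(b). Replace $S^\circ$ and $S''$ by their intersections with $I'$.

The first loss occurs before the thinning, so it too is multiplied by the thinning parameter. The second loss is at most $Ck_{i+1}/\delta$, because $\E\gamma\le\tau_{k_i}+4$. Thus, in each step, $\mathcal H/(k_i-sk)$ decreases and $\mathcal D/(k_i-sk)$ increases by at most $C/\delta$. Since $N=o(\theta)$, condition \eqref{eq:spread} holds at every step. At the end, fix the variables in $I_0$ by a plain transfer, with loss at most $10k_N\le20k'$. We arrive at a $(k',\tau_{k'})$-sample, and
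\[
\Psi_k(\theta)\le\Psi_{k'}(\theta)+CN/\delta+C_\delta .
\]
For the exceptional $\theta$, use plain transfers in place of Lemma \ref{lem:step}. This gives the same inequality with $CLN$ in place of $CN/\delta$. Averaging over $\mathcal J$ proves \eqref{eq:rec}, since $N\to\infty$ with $d$.
\end{proof}

\section{Applications}\label{sec:appl}

In this section $f:\Om_K^n\to\C$ has degree at most $d$, and no constant depends on $K$.

\subsection{Sidon constants}

\begin{prop}
If $d\ge2$ and $f$ has at most $M$ nonzero Fourier coefficients, then
\[
\|\wh f\|_1\le C_\eps d^\eps M^{\frac{d-1}{2d}}\|f\|_\infty .
\]
\end{prop}

\begin{proof}
The coefficients of rank in $(2^j,2^{j+1}]$ have $\ell_1$ norm at most $2^{j/2}t_{2^j}(f)$. Apply Theorem \ref{thm:weak} and sum the geometric series.
\end{proof}

In particular, the characters of degree at most $d$ have Sidon constant at most $C_\eps d^\eps\binom{n+d}d^{(d-1)/(2d)}$.

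\subsection{Subpolynomial constants of strong type}

\begin{prop}
For every $0<\vartheta<1$,
\[
\|\wh f\|_{\frac{2d}{d+\vartheta}}\le C_{\eps,\vartheta}\,d^\eps\|f\|_\infty,\qquad\|\wh f\|_{\frac{2d}{d+1}}\le C_\eps d^\eps(1+\log n)^{\frac{d+1}{2d}}\|f\|_\infty .
\]
\end{prop}

\begin{proof}
Let $0<\vartheta\le1$. By Theorem \ref{thm:weak} and H\"older's inequality, the coefficients of rank in $(M_\ell,M_{\ell+1}]$ have $\ell_{2d/(d+\vartheta)}$ norm at most $C_\eps d^\eps e^{-(1-\vartheta)\ell/2}\|f\|_\infty$. For $\vartheta<1$ these bounds are summable. For $\vartheta=1$, note that $f$ has at most $(n+1)^d$ coefficients, so only $\ell\le\log(n+1)$ occurs.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABKRT} S. Aaronson, S. Ben-David, R. Kothari, S. Rao and A. Tal, \emph{Degree vs.\ approximate degree and quantum implications of Huang's sensitivity theorem}, STOC 2021.

\bibitem{BNPR} A. Barbosa, D. N\'u\~nez-Alarc\'on, D. Pellegrino and A. Raposo Jr., \emph{Polynomial Bohnenblust--Hille bounds and Hardy--Littlewood inequalities for finite local systems}, arXiv:2610.15363.

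\bibitem{BPS} F. Bayart, D. Pellegrino and J. B. Seoane-Sep\'ulveda, \emph{The Bohr radius of the $n$-dimensional polydisk is equivalent to $\sqrt{(\log n)/n}$}, Adv. Math. 264 (2014), 726--746.

\bibitem{BKSVZ} L. Becker, O. Klein, J. Slote, A. Volberg and H. Zhang, \emph{Dimension-free discretizations of the uniform norm by small product sets}, arXiv:2310.07926.

\bibitem{BH} H. F. Bohnenblust and E. Hille, \emph{On the absolute convergence of Dirichlet series}, Ann. of Math. 32 (1931), 600--622.

\bibitem{DMP} A. Defant, M. Masty\l o and A. P\'erez, \emph{On the Fourier spectrum of functions on Boolean cubes}, Math. Ann. 374 (2019), 653--680.

\bibitem{FHKL} Y. Filmus, H. Hatami, N. Keller and N. Lifshitz, \emph{On the sum of the $L_1$ influences of bounded functions}, Israel J. Math. 214 (2016), 167--192.

\bibitem{Iv} P. Ivanisvili, \emph{Polynomial growth of Bohnenblust--Hille constants on the Hamming cube}, arXiv:2609.12427.

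\bibitem{KKLMS} E. Kelman, G. Kindler, N. Lifshitz, D. Minzer and M. Safra, \emph{Towards a proof of the Fourier-entropy conjecture?}, Geom. Funct. Anal. 30 (2020), 1097--1138.

\bibitem{Ko} E. Kosov, \emph{Dimension-free Markov--Bernstein inequalities for product measures}, arXiv:2606.13575.

\bibitem{Ma} K. Marton, \emph{A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory 32 (1986), 445--446.

\bibitem{Mo} A. Montanari, \emph{Estimating random variables from random sparse observations}, European Trans. Telecommun. 19 (2008), 385--403.

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{PR} D. Pellegrino and A. Raposo Jr., \emph{Subexponential Bohnenblust--Hille inequalities on finite cyclic groups}, arXiv:2608.05366.

\bibitem{PT} D. Pellegrino and E. Teixeira, \emph{Polynomial growth of complex polynomial Bohnenblust--Hille constants}, arXiv:2608.16584.

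\bibitem{RT} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, SODA 2012.

\bibitem{STV} J. Slote, C.-K. Tseng and A. Volberg, \emph{An $m^{2.943}$ Bohnenblust--Hille bound on the Boolean cube}, arXiv:2609.21144.

\bibitem{SV} J. Slote and A. Volberg, \emph{Polynomial Bohnenblust--Hille bounds for product of cyclic groups}, arXiv:2609.07758.

\bibitem{SVZ} J. Slote, A. Volberg and H. Zhang, \emph{Bohnenblust--Hille inequality for cyclic groups}, arXiv:2305.10560.

\end{thebibliography}

\end{document}
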